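\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\D}{\mathbb D}
\newcommand{\M}{\mathbb M}
\newcommand{\W}{\mathcal W}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\OO}{\mathcal O}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\sn}{\mathrm{sn}}
\newcommand{\fppf}{\mathrm{fppf}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Syn}{Syn}

\newcounter{ctr}
\numberwithin{ctr}{subsection}
\numberwithin{equation}{ctr}
\theoremstyle{plain}
\newtheorem{theorem}[ctr]{Theorem}
\newtheorem{proposition}[ctr]{Proposition}
\newtheorem{lemma}[ctr]{Lemma}
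\newtheorem{corollary}[ctr]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[ctr]{Definition}
\newtheorem{example}[ctr]{Example}
\newtheorem{remark}[ctr]{Remark}
\newtheorem{para}[ctr]{}
\newtheorem{construction}[ctr]{Construction}
\newtheorem{situation}[ctr]{Situation}

\title{Saturated de Rham--Witt complexes and\\ Dieudonn\'e theory over singular schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over a smooth variety in characteristic $p$, de Jong's theorem classifies $p$-divisible groups by Dieudonn\'e crystals, that is, by modules with a connection, a Frobenius and a Verschiebung. We show that the same classification holds over every seminormal $\F_p$-scheme, in particular over every normal one, if the connection takes its values in the saturated de Rham--Witt complex of Bhatt--Lurie--Mathew. No filtration, finiteness hypothesis or restriction on $p$ is needed. We also classify finite locally free commutative $p$-group schemes over such bases, and we compute the flat cohomology of a $p$-divisible group from a saturated de Rham--Witt complex with coefficients.
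\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Classical crystalline Dieudonn\'e theory}

Let $X$ be a scheme of characteristic $p$. A \emph{Dieudonn\'e crystal} on $X$ is a finite locally free crystal $\mathcal E$ with maps $\varphi\colon F^*\mathcal E\to\mathcal E$ and $\psi\colon\mathcal E\to F^*\mathcal E$ whose composites in both orders are $p$. Grothendieck (\cite{Gr}) proposed to classify $p$-divisible groups by a contravariant functor $\D$ to Dieudonn\'e crystals; we use its construction in \cite{BBM}. On nonsingular bases the proposal succeeds.

\begin{theorem}\label{thm:classical}
(\cite{Lau2}; also a consequence of \cite{ALB}) If $X$ locally has a $p$-basis, finite or not, then $\D$ is an anti-equivalence from $p$-divisible groups to Dieudonn\'e crystals on $X$.
\end{theorem}

The case of smooth varieties is due to de Jong (\cite{dJ2}), and that of perfect schemes to Gabber (see \cite{Lau1}). For excellent local complete intersections $\D$ is still fully faithful (\cite{dJM}). It gives a classification there once a Hodge filtration is required (\cite{Lau2}, \cite{ALB}). Beyond complete intersections, torsion in PD-envelopes gets in the way. For example, $\D$ is not fully faithful over $k[x,y]/(x,y)^2$; see \cite[\S 3]{Lau2}.

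Several theories overcome this by replacing Dieudonn\'e crystals with richer objects. Lau's divided Dieudonn\'e crystals (\cite{Lau2}) work over all $F$-finite noetherian schemes. Over general bases one has the prismatic $F$-gauges of Gardner--Madapusi and Madapusi--Mondal (\cite{GM}, \cite{MM}) and the sheared displays of Hoff--Lau (\cite{HL}). In each case a filtration and a divided Frobenius are part of the data, and the objects are built from PD-envelopes or by flat descent.

\subsection{Saturated Dieudonn\'e modules}

The saturated de Rham--Witt complex $\W\Omega_X^*$ of Bhatt--Lurie--Mathew (\cite{BLM}) is $p$-torsionfree for every $X$, and it is expected to be better suited to singular schemes than the crystalline site. Ogus (\cite{Og}) confirmed this for toroidal singularities. Fernando (\cite{Fe}) constructed a version with coefficients in a unit-root $F$-crystal, and raised the problem of going beyond the unit-root case (\cite[\S 1.6]{Fe}). His coefficients come from the crystalline site. Here we let the saturated complex supply the coefficients too.

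The term $\W\Omega_X^0$ is the sheaf of Witt vectors of the seminormalization $X^{\sn}$, and the whole complex depends only on $X^{\sn}$. So assume that $X$ is seminormal. Examples include normal schemes, perfect schemes and normal crossings varieties.

\begin{mydef}\label{def:intro}
A \emph{Dieudonn\'e module} on $X$ is a finite locally free $W\OO_X$-module $M$ with a connection $\nabla\colon M\to M\otimes\W\Omega^1_X$ and horizontal maps $\varphi\colon F^*M\to M$ and $\psi\colon M\to F^*M$ such that $\varphi\psi=p$ and $\psi\varphi=p$.
\end{mydef}

Evaluating $\D(G)$ on Witt vectors gives a Dieudonn\'e module $\M(G)$ for every $p$-divisible group $G$.

\subsection{Summary of main results}

\begin{theorem}\label{thm:A}
(See \S\S\ref{sec:ff}--\ref{sec:es}.) For every seminormal $\F_p$-scheme $X$, the functor $\M$ is an anti-equivalence from $p$-divisible groups to Dieudonn\'e modules on $X$. It preserves and reflects short exact sequences.
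\end{theorem}

The torsion analogue needs one extra axiom, already on smooth varieties (Definition \ref{def:DM} and Remark \ref{rmk:axiom}).

\begin{theorem}\label{thm:B}
(See \S\ref{sec:finite}.) For every seminormal $\F_p$-scheme $X$, the functor $\M$ is an anti-equivalence from finite locally free commutative group schemes of $p$-power order to torsion Dieudonn\'e modules on $X$.
\end{theorem}

A Dieudonn\'e module $M$ has a saturated de Rham--Witt complex $M\otimes\W\Omega^*_X$. Let $\Syn(M)$ be the fiber of ``Frobenius divided by $p$, minus $1$'' on it (Construction \ref{con:syn}).

\begin{theorem}\label{thm:C}
(See \S\ref{sec:cohomology}.) Let $G$ be a $p$-divisible group on a seminormal $\F_p$-scheme $X$, with dual $G^\vee$. There is a natural isomorphism
$$R\varprojlim_n R\Gamma_{\fppf}(X,G[p^n])\simeq R\Gamma\big(X,\Syn(\M(G^\vee))\big).$$
\end{theorem}

For smooth bases, formulas of this kind appear in \cite{KT}; a version for $F$-gauges is in \cite{MM}. Theorem \ref{thm:A} also has consequences whose statements do not involve the saturated complex.

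\begin{corollary}\label{cor:crystals}
On a seminormal $\F_p$-scheme $X$, the classical functor $\D$ has a left inverse. Moreover, a $p$-divisible group on an open subscheme extends to $X$ if and only if its Dieudonn\'e crystal does.
\end{corollary}

\begin{corollary}\label{cor:toric}
On a normal affine toric variety over a perfect field of characteristic $p$, the $p$-divisible groups are classified by Dieudonn\'e modules on the toric lift whose connection takes values in Danilov's differentials (Example \ref{ex:models}).
\end{corollary}

\subsection{New ingredients}

We deduce everything from Theorem \ref{thm:classical}. Full faithfulness is the easier half: a function on $X_{\perf}$ descends to a seminormal $X$ as soon as it does so at each point, which reduces us to perfect rings and fields.

For essential surjectivity, write $R$ as a quotient of an ind-smooth ring $P$. We show that Dieudonn\'e modules over $R$ lift to $P$, locally in the pro-\'etale topology. First, the saturation axiom forces every Dieudonn\'e module to be a display in the sense of Zink (\cite{Zi}). Thus the filtration and the divided Frobenius exist automatically, and a Dieudonn\'e module is a solution of a single matrix equation.

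Second, we must lift that solution along $\W\Omega^1_P\to\W\Omega^1_R$, a map whose kernel and cokernel have no evident description. We prove that, modulo $V$, Frobenius is locally nilpotent on the cokernel, and locally finite on the kernel up to exact forms. The obstructions can then be removed by solving Artin--Schreier equations. This last step resembles the rigidity argument for logarithmic forms in \cite[\S 4]{CMM}.

\subsection{Outline}

Section \ref{sec:prelim} collects background. Section \ref{sec:equations} proves the approximation result on which all three theorems rest. Section \ref{sec:definition} defines our categories and establishes the normal form. Section \ref{sec:lift} compares them with modules on a lift with Frobenius, extending a theorem of Bloch. The main results are proved in Section \ref{sec:main}.

\subsection{Future directions}

We treat only Hodge weights $0$ and $1$. Our lifting argument uses that integrability of the connection is automatic in this range, and we make no claim about higher weights. We also say nothing about groups on non-seminormal bases: for an arbitrary $X$, our categories classify groups on $X^{\sn}$. It would be interesting to know whether displays with a connection in the classical de Rham--Witt complex recover the difference.

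\subsection{Notation}

We write $R_{\perf}$ for the colimit of an $\F_p$-algebra $R$ along Frobenius, and $\kappa(x)$ for a residue field. We abbreviate $\W\Omega^*_R$ to $\A_R^*$ and put $\Fil^r=V^r\A_R^*+dV^r\A_R^*$, so that $\W_r\Omega^*_R=\A_R^*/\Fil^r$. Operators, congruences and membership statements apply to vectors and matrices entry by entry. An \emph{isogeny matrix} is a square matrix $\iota$ over $W(R)$ such that $\iota\iota'=\iota'\iota=p^n$ for some $\iota'$ and $n$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Seminormal rings}

\begin{para}
A ring is \emph{seminormal} if every solution of $x^2=y^3$ has the form $(t^3,t^2)$ for a unique $t$. Such a ring is reduced. An integral extension is \emph{subintegral} if it induces a bijection on spectra and isomorphisms on residue fields. By \cite{Sw}, every subintegral extension is obtained by repeatedly adjoining elements whose square and cube are already present. Hence a seminormal ring has no proper reduced subintegral extension.
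\end{para}

\begin{lemma}\label{lem:sn}
Let $R$ be a seminormal $\F_p$-algebra.
\begin{enumerate}
\item[(a)] If the image of $a\in R_{\perf}$ in $\kappa(x)_{\perf}$ lies in $\kappa(x)$ for every $x\in\Spec R$, then $a\in R$.
\item[(b)] Every finite subset of $R$ lies in a finitely generated seminormal subring.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), the extension $R\subset R[a]$ is reduced and subintegral. For (b), let $R_1\subset R$ be finitely generated. Its seminormalization $R_1^{\sn}$ lies in its normalization, so is finite over $R_1$. The canonical map $R_1^{\sn}\to R$ is injective, because $R_1^{\sn}$ is reduced and each of its elements has a power in $R_1$.
\end{proof}

\subsection{The saturated complex of a seminormal ring}

\begin{proposition}\label{prop:BLM}
(\cite[\S\S 2--6]{BLM}) Let $R$ be an $\F_p$-algebra.
\begin{enumerate}
\item The dg-algebra $\A_R^*$ is $p$-torsionfree. Its terms are complete for the filtration $\Fil^r$ and for the $p$-adic topology. The map $F$ is a ring homomorphism, and
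$$FV=VF=p,\quad FdV=d,\quad dF=pFd,\quad Vd=pdV,\quad xV(y)=V(F(x)y).$$
\item If $dx\in p^r\A_R^*$, then $x\in F^r\A_R^*$. If $px\in\Fil^{r+1}$, then $x\in\Fil^r$.
\item We have $\A_R^*=\A^*_{R^{\sn}}$ and $\A^0_R=W(R^{\sn})$.
\item If $R$ is reduced, then $\Omega^*_{W(R)}$ carries a natural operator $F$, and $\A^*_R$ is the completion of its saturation. Every element of the saturation is sent into the image of $\Omega^*_{W(R)}$ by some power of $F$.
\item Each $\W_r\Omega^*_R$ commutes with filtered colimits in $R$. If $R\to R'$ is \'etale, then $\W_r\Omega^*_{R'}=W_r(R')\otimes_{W_r(R)}\W_r\Omega^*_R$.
\item If $R$ is ind-smooth over $\F_p$, then $\W_1\Omega_R^*=\Omega^*_R$. If $R$ is perfect, then $\A_R^*=W(R)$.
\end{enumerate}
\end{proposition}

By (1), $V$ is injective and $V^r\A^*_R$ is an $F$-stable ideal. By (3) and (5), an ind-\'etale algebra over a seminormal ring is seminormal, and $\A^i_R$ satisfies descent along faithfully flat ind-\'etale maps.

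\begin{lemma}\label{lem:basic}
Let $R$ be seminormal.
\begin{enumerate}
\item[(a)] For $w\in W(R)$, we have $dVw\in V\A^1_R$ if and only if $w\in FW(R)$.
\item[(b)] The operator $F$ is locally nilpotent on the cokernel of $\Omega^1_{W(R)}\to\A^1_R/V\A^1_R$.
\item[(c)] An $h\times h$ isogeny matrix is injective on $(\A^i_R)^h$. Its cokernel is the limit of its cokernels on $(\W_r\Omega^i_R)^h$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) If $dVw=V\beta$, then applying $F$ gives $dw=p\beta$. So $w\in F\A^0_R=FW(R)$. Conversely, $dVFc=VFdc$.

(b) Write a given form as $\omega+V\beta+dVb$, with $\omega$ in the saturation of $\Omega^*_{W(R)}$. A power of $F$ carries $\omega$ into the image of $\Omega^1_{W(R)}$. Since $R$ is seminormal, $b\in W(R)$, so $dVb$ already lies in that image.

(c) Injectivity follows from $p$-torsionfreeness. The kernels at finite levels are killed by a fixed power of $p$, so they form a pro-zero system by Proposition \ref{prop:BLM}(2). The assertion follows by passing to the limit.
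\end{proof}

\section{Frobenius equations in the saturated complex}\label{sec:equations}

\subsection{The split situation}

\begin{situation}\label{sit:split}
(\emph{The split situation}) Let $P$ be ind-\'etale over a polynomial $\F_p$-algebra in any set of variables. Assume that every faithfully flat \'etale $P$-algebra admits a retraction to $P$. Let $R=P/I$ be a seminormal quotient, possibly zero. We write
$$\pi\colon \B^*=\A^*_P\longrightarrow\A^*=\A^*_R$$
for the natural map, and $W(I)$ for its kernel in degree $0$. A bar denotes reduction to $\W_1\Omega_P^*=\Omega^*_P$.
\end{situation}

\begin{para}\label{para:covers}
We can always reach this situation by a cover. Let $R$ be seminormal, and let $P_0\to R$ be a surjection from a localization of a polynomial ring. By \cite[Corollary 2.2.14]{BS}, there is a faithfully flat ind-\'etale $P_0$-algebra $P$ with the retraction property. Then $P\to P\otimes_{P_0}R$ is as in Situation \ref{sit:split}, and its target is faithfully flat and ind-\'etale over $R$. Note that $P$ is ind-smooth and that the variables form a $p$-basis of it.
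\end{para}

\subsection{Approximation}

We work in the split situation. The next lemma is the local finiteness of Frobenius mentioned in the introduction.

\begin{lemma}\label{lem:finite}
Let $K=\ker(\Omega^1_P\to\W_1\Omega^1_R)$. For every finite subset $S\subset K$, there are $e_1,\dots,e_m\in\B^1$ with $\pi e_j\in V\A^1$ such that $\sum_j P\bar e_j$ contains $S$ and all the $\overline{Fe_j}$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:sn}(b), $P$ is the filtered union of the finitely generated subrings $P_1$ whose image $R_1\subset R$ is seminormal. By Proposition \ref{prop:BLM}(5), $K$ is the colimit of the modules
$$K_1=\ker(\Omega^1_{P_1}\to\W_1\Omega^1_{R_1}).$$
Choose $P_1$ so that $S$ comes from $K_1$. This module is finitely generated, since $P_1$ is noetherian. Lift its generators to $e_1,\dots,e_m\in\Omega^1_{W(P_1)}$.

The image of $e_j$ in $\A^1_{R_1}$ has the form $V\beta_j+dVb_j$, where $b_j\in W(R_1)$ because $R_1$ is seminormal. Lift $b_j$ to $\tilde b_j\in W(P_1)$ and replace $e_j$ by $e_j-dV\tilde b_j$. This does not change the image of $e_j$ in $\Omega^1_{P_1}$. Now $e_j$ maps to $V\beta_j$, so $Fe_j\in\Omega^1_{W(P_1)}$ maps to $p\beta_j$. Hence the image of $Fe_j$ in $\Omega^1_{P_1}$ lies in $K_1$. The images of the $e_j$ in $\B^1$ have the required properties.
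\end{proof}

\begin{proposition}\label{prop:approx}
Let $\alpha$ be an $n\times n$ matrix over $W(P)$, and let $T=1-\alpha F$ act on $n$-vectors over $\B^1$ and over $\A^1$. Let $r\ge0$. All congruences below are modulo $V^{r+1}$.
\begin{enumerate}
\item[(a)] Let $\delta\in V^r\A^1$. If $T\delta$ is congruent to an element of $\pi(V^r\B^1)$, then so is $\delta$.
\item[(b)] Let $\epsilon\in V^r\B^1$ with $\pi\epsilon\equiv0$. Then $\epsilon\equiv T\eta+du$ for some $u\in V^{r+1}W(I)$ and some $\eta\in V^r\B^1$ with $\pi\eta\equiv0$.
\item[(c)] Let $\epsilon\in V^r\A^1$. Then $\epsilon\equiv T\eta+du$ for some $u\in V^{r+1}W(R)$ and $\eta\in V^r\A^1$.
\end{enumerate}
\end{proposition}
\begin{proof}
We have $TV^r=V^r(1-F^r(\alpha)F)$ and $V^rdu=d(p^rV^ru)$. Since $V$ is injective, we may therefore assume $r=0$.

(a) The image of $\pi$ contains that of $\Omega^1_{W(R)}$. By Lemma \ref{lem:basic}(b), $\alpha F$ is locally nilpotent on $n$-vectors over $\A^1/(\pi\B^1+V\A^1)$. So $T$ is bijective there.

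(b) The entries of $\bar\epsilon$ lie in $K$. Apply Lemma \ref{lem:finite} to them, and write
$$\bar\epsilon=\sum_k\epsilon_k\bar e_k,\qquad \overline{Fe_j}=\sum_kc_{jk}\bar e_k,$$
with $\epsilon_k\in P^n$ and $c_{jk}\in P$. Consider the equations
$$z_k-\bar\alpha\sum_jc_{jk}z_j^{(p)}=\epsilon_k\qquad(1\le k\le m)$$
in unknown $n$-vectors $z_k$, where $(p)$ denotes the entrywise $p$-th power. The Jacobian matrix is the identity, so they define an \'etale $P$-algebra. It is faithfully flat, because over an algebraically closed field an \'etale endomorphism of $\mathbb G_a^{mn}$ is surjective. Thus there is a solution over $P$.

Put $\eta=\sum_j[z_j]e_j$. Then $\pi\eta\in V\A^1$ and $\overline{T\eta}=\bar\epsilon$. Hence $\epsilon-T\eta=V\beta+dVw$ with $w\in W(P)$. Applying $\pi$ gives $dV\pi(w)\in V\A^1$. By Lemma \ref{lem:basic}(a), $\pi(w)\in FW(R)$, so $w=Fc+w'$ with $c\in W(P)$ and $w'\in W(I)$. As $dVFc\in V\B^1$, we may take $u=Vw'$.

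(c) By the bijectivity proved in (a), we may assume that $\epsilon=\pi\tilde\epsilon$. Apply (b) to $\tilde\epsilon$ and the zero quotient of $P$, and then apply $\pi$.
\end{proof}

\section{Definition and first properties}\label{sec:definition}

\subsection{Dieudonn\'e modules}

\begin{para}
Let $X$ be a seminormal $\F_p$-scheme, and let $M$ be a Zariski sheaf of $W\OO_X$-modules with a connection $\nabla\colon M\to M\otimes\W\Omega^1_X$. We write $F$ also for the map
$$M\otimes\W\Omega^i_X\to F^*M\otimes\W\Omega^i_X,\qquad m\otimes\omega\mapsto(1\otimes m)\otimes F\omega.$$
The absolute Frobenius acts on $\W\Omega^i_X$ by $p^iF$ (\cite[Lemma 4.3.11]{Fe}). Accordingly we give $F^*M$ the connection with $\nabla F=pF\nabla$. Given a horizontal map $\varphi\colon F^*M\to M$, we put $\Phi=\varphi F$, so that $\nabla\Phi=p\Phi\nabla$.
\end{para}

\begin{mydef}\label{def:DM}
Consider tuples $(M,\nabla,\varphi,\psi)$ with $\varphi\colon F^*M\to M$ and $\psi\colon M\to F^*M$ horizontal, $\varphi\psi=p$ and $\psi\varphi=p$. Morphisms are linear maps commuting with $\nabla$, $\varphi$ and $\psi$. Such a tuple is a \emph{Dieudonn\'e module} if $M$ is finite locally free. It is a \emph{torsion Dieudonn\'e module} if
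\begin{enumerate}
\item $M$ is locally the cokernel of an isogeny matrix, and
\item $M$ is generated by the local sections $y$ for which there is a local section $x$ with
$$\psi y=Fx\qquad\text{and}\qquad\nabla y=\Phi\nabla x.$$
\end{enumerate}
We call such an $(x,y)$ a \emph{divided pair}; one should think of $y$ as $\Phi(x)/p$.
\end{mydef}

\begin{remark}\label{rmk:axiom}
When $\varphi=\psi=0$, axiom (2) says that $M$ is generated by horizontal sections. So it is not automatic. Related refinements of the notion of a torsion Dieudonn\'e module appear in \cite{dJ1} and \cite{Lz}.
\end{remark}

\begin{para}\label{para:affine}
The sheaves $\W\Omega^i_X$ have no higher cohomology on affines. So on an affine open $\Spec R$ where $M$ is free, or is the cokernel of an isogeny matrix, we may work with $W(R)$-modules and $\A^1_R$. By Lemma \ref{lem:basic}(c), a presentation by an isogeny matrix remains a short exact sequence after applying $F^*$ or tensoring with $\A^i_{R'}$, for any seminormal $R$-algebra $R'$. We will use two consequences.

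First, morphisms in both categories descend along faithfully flat ind-\'etale maps. Second, suppose a Dieudonn\'e module maps onto a torsion Dieudonn\'e module. By Schanuel's lemma the kernel is locally free, and its inclusion is locally an isogeny matrix. So the kernel inherits $\nabla$, $\varphi$ and $\psi$, and it is a Dieudonn\'e module.
\end{para}

\begin{lemma}\label{lem:integrable}
The connection of a Dieudonn\'e module is integrable.
\end{lemma}
\begin{proof}
Its curvature $c$ satisfies $c\varphi=p^2\varphi F(c)$, and hence $c=p\,\varphi F(c)\psi$. So $c$ is divisible by every power of $p$.
\end{proof}

\subsection{A normal form}

\begin{para}
Fix $0\le a\le h$, and put $\mu=\mathrm{diag}(p\cdot1_a,1_{h-a})$ and $\mu'=\mathrm{diag}(1_a,p\cdot1_{h-a})$. For $h\times h$ matrices $g$ over $W(R)$ and $\theta$ over $\A^1_R$, set
$$E(g,\theta)=dg+\theta g-g\mu F(\theta)\mu'.$$
A matrix $\varphi$ is horizontal for the connection $d+\theta$ on $W(R)^h$ exactly when
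\begin{equation}\label{eqn:horizontal}
d\varphi+\theta\varphi=p\,\varphi F(\theta).
\end{equation}
For $\varphi=g\mu$ this says $E(g,\theta)\mu=0$. So for invertible $g$, the data
$$\nabla=d+\theta,\qquad\varphi=g\mu,\qquad\psi=\mu'g^{-1}$$
form a Dieudonn\'e module if and only if $E(g,\theta)=0$. We denote it by $M(g,\theta)$.
\end{para}

\begin{proposition}\label{prop:normal}
Every Dieudonn\'e module is Zariski locally of the form $M(g,\theta)$.
\end{proposition}
\begin{proof}
Assume that $X=\Spec R$ and $M=W(R)^h$. In this proof a bar denotes reduction modulo $\Fil^1$. Over each discrete valuation ring $W(\kappa(x)_{\perf})$, the elementary divisors of $\varphi$ are $1$ or $p$. So the ranks of $\bar\varphi$ and $\bar\psi$ at $x$ add up to $h$. Both ranks are lower semicontinuous, so we may assume that they are constant, equal to $h-a$ and $a$. Since $R$ is reduced, $\bar\varphi$ has locally free cokernel. After localizing and permuting the basis, $\ker\bar\varphi$ is spanned by the columns of a block matrix $\binom{1}{b}$.

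Over $\kappa(x)$, equation \eqref{eqn:horizontal} gives $d\bar\varphi=-\bar\theta\bar\varphi$. Differentiating $\bar\varphi\binom1b=0$ therefore gives $\bar\varphi\binom{0}{db}=0$. The last $h-a$ columns of $\bar\varphi$ are independent, so $db=0$ in $\Omega^1_{\kappa(x)}$. Thus the entries of $b$ are $p$-th powers in every residue field. By Lemma \ref{lem:sn}(a), $b=c^{(p)}$ for a matrix $c$ over $R$.

Change the basis by $\left(\begin{smallmatrix}1&0\\ {[c]}&1\end{smallmatrix}\right)$. The first $a$ columns of $\varphi$ now form a matrix $Vw$. Equation \eqref{eqn:horizontal} shows that $dVw\in V\A^1_R$. By Lemma \ref{lem:basic}(a), $w\in FW(R)$, so $Vw$ is divisible by $p$. Hence $\varphi=g\mu$ for some $g$. As $\det\varphi$ has valuation $a$ in every $W(\kappa(x)_{\perf})$, the matrix $g$ is invertible.
\end{proof}

\subsection{The Dieudonn\'e functor}

\begin{construction}\label{con:functor}
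Let $\mathcal E$ be a Dieudonn\'e crystal on $X$. Its value on the PD-thickening $W_r(X)$ has a connection with values in the PD-differentials of $W_r(X)$ (\cite[II, Proposition 1.1.5]{Et}). These differentials map to $\W_r\Omega^1_X$ (\cite[Lemma 3.3.4]{Fe}). The limit over $r$ is a Dieudonn\'e module $M(\mathcal E)$. For a $p$-divisible group $G$ we put $\M(G)=M(\D(G))$.

Now let $H$ be a finite locally free commutative group scheme of $p$-power order, and define $\M(H)$ from $\D(H)$ by the same limit. By Raynaud's theorem, $H$ is Zariski locally the kernel of an isogeny $G_0\to G_1$ of $p$-divisible groups. For any such isogeny, $\D(H)$ is the cokernel of $\D(G_1)\to\D(G_0)$ (\cite[\S\S 3.1, 3.3]{BBM}). By Lemma \ref{lem:basic}(c), the connection passes to the limit and there is an exact sequence
$$0\to\M(G_1)\to\M(G_0)\to\M(H)\to0.$$
In $M(g,\theta)$, with standard basis $v_1,\dots,v_h$, the equation $E(g,\theta)=0$ shows that $(\mu'v_i,gv_i)$ is a divided pair for each $i$. So Proposition \ref{prop:normal} implies that $\M(H)$ is a torsion Dieudonn\'e module. Both functors commute with base change between seminormal schemes.
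\end{construction}

\section{Comparison with a lift with Frobenius}\label{sec:lift}

Bloch (\cite{Bl}) showed that locally free crystals on a smooth variety are equivalent to nilpotent integrable de Rham--Witt connections. We need a version for non-noetherian rings. We follow his method of successive changes of basis, using only the axioms of a strict Dieudonn\'e algebra, so that the result covers some singular rings as well.

\subsection{Models}

\begin{mydef}
Let $R$ be seminormal. A \emph{model} of $R$ is a Dieudonn\'e algebra $\CC^*$ with $p$-complete, $p$-torsionfree terms, together with a map of Dieudonn\'e algebras $\CC^*\to\A^*_R$ inducing an isomorphism $\CC^*/p\to\W_1\Omega^*_R$. A \emph{Dieudonn\'e module over $\CC^*$} is defined as in Definition \ref{def:intro}, using finite projective $\CC^0$-modules and connections with values in $\CC^1$.
\end{mydef}

By Proposition \ref{prop:BLM}(2) and induction, the preimage of $\Fil^r$ in $\CC^*$ is $p^r\CC^*$. We may therefore regard $\CC^*$ as a subalgebra of $\A^*_R$. Lemma \ref{lem:integrable} holds over $\CC^*$ with the same proof.

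\begin{example}\label{ex:models}
(1) Let $P$ be ind-smooth with a $p$-basis. It has a $p$-complete flat lift $\widetilde P$ with Frobenius (\cite[\S 1]{BM}). The resulting map $\widetilde P\to W(P)$ makes $\widehat\Omega^*_{\widetilde P}$ a model, by Proposition \ref{prop:BLM}(6).

(2) Let $k$ be a perfect field and $Q$ a normal affine monoid. Write $\langle m\rangle$ for the group generated by the smallest face of $Q$ containing $m$. Danilov's complex is the $p$-completion of
$$\bigoplus_{m\in Q}W(k)\chi^m\otimes{\textstyle\bigwedge}^*\langle m\rangle,\qquad d(\chi^m\otimes\omega)=\chi^m\otimes m\wedge\omega,\quad F(\chi^m\otimes\omega)=\chi^{pm}\otimes\omega.$$
Ogus showed that its strictification is $\W\Omega^*_{k[Q]}$ and that its reduction modulo $p$ is $\W_1\Omega^*_{k[Q]}$ (\cite[\S 2]{Og}; see also \cite[\S 4.3]{Il}). So it is a model of $k[Q]$.
\end{example}

\subsection{Descent to a model}

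Fix a model $\CC^*\subset\A^*=\A^*_R$. Tensor products in this subsection are over $\CC^0$.

\begin{lemma}\label{lem:gauge}
Let $L$ be a finite projective $\CC^0$-module with a connection $\nabla$ over $\CC^*$, and let $r\ge1$.
\begin{enumerate}
\item[(a)] We have $L\otimes\Fil^r\A^1=L\otimes V^r\A^1+\nabla(L\otimes V^r\A^0)$.
\item[(b)] If $x\in L\otimes V^r\A^i$ and $\nabla x\in L\otimes(\CC^{i+1}+V^r\A^{i+1})$, then $x\in L\otimes(p^r\CC^i+\Fil^{r+1}\A^i)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $V^r\A^*$ is an ideal, neither statement depends on $\nabla$. Both pass to direct sums and summands, so we may take $(L,\nabla)=(\CC^0,d)$. Then (a) is the definition of $\Fil^r$.

In (b), write $x=V^ry$ and $dx=c+V^r\beta$ with $c\in\CC^{i+1}$. Then $c\in\Fil^r$, so $c\in p^r\CC^{i+1}$. Applying $F^r$ gives $dy\in p^r\A^{i+1}$. Hence $y=F^rz$ for some $z$, and
$$x=p^rz\in p^r(\CC^i+\Fil^1)\subset p^r\CC^i+\Fil^{r+1}.\qedhere$$
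\end{proof}

\begin{proposition}\label{prop:model}
Extension of scalars is an equivalence between finite projective modules with integrable connection over $\CC^*$ and over $\A^*$. Consequently it is an equivalence between Dieudonn\'e modules over $\CC^*$ and on $\Spec R$.
\end{proposition}
\begin{proof}
For full faithfulness, let $L=\Hom(N,N')$ and let $s\in L\otimes\A^0$ be horizontal. Suppose that $s=s_r+x_r$ with $s_r\in L$ and $x_r\in L\otimes V^r\A^0$; this is possible for $r=1$. Then $\nabla x_r=-\nabla s_r$ lies in $L\otimes\CC^1$. Lemma \ref{lem:gauge}(b) gives such a decomposition for $r+1$, with $s_{r+1}\equiv s_r\pmod{p^r}$. So $s=\lim s_r\in L$.

Now let $(M,\nabla)$ be given over $\A^*$. Finite projective $R$-modules lift to $\CC^0$ and to $W(R)$, uniquely up to isomorphism. So $M=N\otimes\A^0$ for a finite projective $\CC^0$-module $N$. Put $L=\End(N)$. Suppose that $\nabla=\nabla_r+\theta$, where $\nabla_r$ is a connection over $\CC^*$ and $\theta\in L\otimes\Fil^r\A^1$; again this is possible for $r=1$.

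By Lemma \ref{lem:gauge}(a), there is $u\in L\otimes V^r\A^0$ with $\theta-\nabla_ru\in L\otimes V^r\A^1$. Replacing $\nabla$ by $(1-u)^{-1}\nabla(1-u)$, we arrange that $\theta\in L\otimes V^r\A^1$. Integrability gives
$$\nabla_r\theta=-\nabla_r^2-\theta\wedge\theta\in L\otimes(\CC^2+V^r\A^2).$$
By Lemma \ref{lem:gauge}(b), we obtain a decomposition for $r+1$ with $\nabla_{r+1}\equiv\nabla_r\pmod{p^r}$. The product of the automorphisms $1-u$ converges and carries $\nabla$ to $\lim\nabla_r$. This connection is integrable because $\CC^*\subset\A^*$.

The last assertion follows from Lemma \ref{lem:integrable}, since extension of scalars commutes with $F^*$.
\end{proof}

\begin{corollary}\label{cor:regular}
The functor $\M$ is an anti-equivalence from $p$-divisible groups to Dieudonn\'e modules on $\Spec P$ if $P$ is perfect, or if $P$ is ind-smooth with a $p$-basis. In particular this holds for every field of characteristic $p$.
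\end{corollary}
\begin{proof}
The perfect case is Theorem \ref{thm:classical} itself. In the other case, Dieudonn\'e crystals are the same as Dieudonn\'e modules $N$ over $\widehat\Omega^*_{\widetilde P}$ whose connection is integrable and topologically quasi-nilpotent (\cite[\S 1.3]{BM}). Integrability is automatic. So is quasi-nilpotence, because $\varphi$ and $\psi$ exhibit $N/p$ as an extension of a submodule of $F^*N/p$ by a quotient of $F^*N/p$. The maps $\widetilde P/p^r\to W_r(P)$ are PD-morphisms commuting with Frobenius. Hence $\mathcal E\mapsto M(\mathcal E)$ is the equivalence of Proposition \ref{prop:model}, and we conclude by Theorem \ref{thm:classical}.
\end{proof}

\section{Proofs of main results}\label{sec:main}

Throughout this section, $X$ is a seminormal $\F_p$-scheme.

\subsection{Full faithfulness and exactness}\label{sec:ff}

\begin{proposition}\label{prop:ff}
On $p$-divisible groups, $\M$ is fully faithful, and it preserves and reflects short exact sequences.
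\end{proposition}
\begin{proof}
We may assume that $X=\Spec R$. Let $f\colon\M(G')\to\M(G)$ be a morphism. By Corollary \ref{cor:regular}, it comes from a unique $u\colon G\to G'$ over $R_{\perf}$, and from a unique $u_x$ over each $\kappa(x)$. These two maps agree over $\kappa(x)_{\perf}$.

Fix $n$. Locally on $\Spec R$, the map induced by $u$ between the coordinate rings of $G'[p^n]$ and $G[p^n]$ is given by a matrix over $R_{\perf}$, in bases defined over $R$. The image of this matrix at any $x$ is the matrix of $u_x$, so it has entries in $\kappa(x)$. By Lemma \ref{lem:sn}(a), the matrix has entries in $R$. Since $R\subset R_{\perf}$, it follows that $u$ descends uniquely to a homomorphism over $R$. We have $\M(u)=f$ because $W(R)\subset W(R_{\perf})$.

A three-term complex of $p$-divisible groups is short exact if and only if it is so on geometric fibers, by the fiberwise criterion for flatness. A three-term complex of finite projective $W(R)$-modules is short exact if and only if it is so over every $W(\overline{\kappa(x)})$, since $VW(R)$ lies in the Jacobson radical. The statement on exactness thus reduces to classical Dieudonn\'e theory over algebraically closed fields.
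\end{proof}

\subsection{Essential surjectivity}\label{sec:es}

\begin{proposition}\label{prop:lift}
In the split situation, let $M(g,\theta)$ be a Dieudonn\'e module over $R$, and assume that $g$ lifts to $\GL_h(W(P))$. Then $M(g,\theta)$ lifts to a Dieudonn\'e module over $P$.
\end{proposition}
\begin{proof}
Suppose we have a lift $\tilde g\in\GL_h(W(P))$ of $g$ and a matrix $\tilde\theta$ over $\B^1$ with
\begin{equation}\label{eqn:stage}
\pi\tilde\theta\equiv\theta\quad\text{and}\quad E(\tilde g,\tilde\theta)\equiv0\pmod{V^r}.
\end{equation}
For $r=0$ this is no condition. We show how to pass from $r$ to $r+1$. Put
$$\epsilon=E(\tilde g,\tilde\theta)\tilde g^{-1},\qquad\delta=\theta-\pi\tilde\theta,\qquad T\eta=\eta-\tilde g\mu F(\eta)\mu'\tilde g^{-1}.$$
The operator $T$ has the shape required in Proposition \ref{prop:approx}, with $n=h^2$. Adding $\eta$ to $\tilde\theta$ adds $T\eta$ to $\epsilon$. Since $E(g,\theta)=0$, it follows that $T\delta=-\pi\epsilon$.

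By Proposition \ref{prop:approx}(a), we can change $\tilde\theta$ by an element of $V^r\B^1$ so that $\delta\in V^{r+1}\A^1$. Then $\epsilon$ still lies in $V^r\B^1$, and $\pi\epsilon\in V^{r+1}\A^1$. By Proposition \ref{prop:approx}(b),
$$\epsilon\equiv T\eta+du\pmod{V^{r+1}},$$
where $\eta\in V^r\B^1$, $\pi\eta\in V^{r+1}\A^1$ and $u\in V^{r+1}W(I)$. The matrix $(1-u)\tilde g$ is again an invertible lift of $g$. As $V^{r+1}\B^*$ is an ideal,
$$E\big((1-u)\tilde g,\ \tilde\theta-\eta\big)\equiv(\epsilon-T\eta-du)\tilde g\equiv0\pmod{V^{r+1}}.$$
So this pair satisfies \eqref{eqn:stage} for $r+1$.

The corrections at stage $r$ lie in $\Fil^r$. The pairs therefore converge to a lift of $(g,\theta)$ on which $E$ vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $M$ be a Dieudonn\'e module. By Proposition \ref{prop:ff}, it remains to show that $M$ comes from a $p$-divisible group, and we may do so Zariski locally. By Proposition \ref{prop:normal}, assume that $X=\Spec R$ and $M=M(g,\theta)$.

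Choose a surjection $P_0\to R$ from a polynomial ring, and lift $g$ to a matrix over $W(P_0)$. Invert in $P_0$ the first Witt coordinate of its determinant. Then \ref{para:covers} gives a split situation $P\to R'$ in which $g$ lifts to an invertible matrix, with $R'$ faithfully flat and ind-\'etale over $R$. By Proposition \ref{prop:lift}, $M_{R'}$ lifts to $P$. By Corollary \ref{cor:regular}, the lift comes from a $p$-divisible group. Hence $M_{R'}\simeq\M(G')$ for some $G'$ over $R'$.

The tensor powers of $R'$ over $R$ are seminormal. So Proposition \ref{prop:ff} transports the descent datum of $M_{R'}$ to $G'$. By faithfully flat descent, $G'$ comes from a $p$-divisible group $G$ over $R$. The isomorphism descends to $M\simeq\M(G)$ by \ref{para:affine}.
\end{proof}

\begin{proof}[Proofs of Corollaries \ref{cor:crystals} and \ref{cor:toric}]
The left inverse of $\D$ is $\mathcal E\mapsto\M^{-1}(M(\mathcal E))$. It commutes with restriction to open subschemes. So it sends an extension of $\D(G)$ to an extension of $G$; the converse is clear. Corollary \ref{cor:toric} follows from Theorem \ref{thm:A}, Proposition \ref{prop:model} and Example \ref{ex:models}(2).
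\end{proof}

\subsection{Finite locally free group schemes}\label{sec:finite}

We reduce to $p$-divisible groups, as in \cite{dJ1} and \cite[\S 2.3]{Ki}. The main point is the following counterpart of Raynaud's theorem.

\begin{proposition}\label{prop:resolve}
After Zariski localization and a faithfully flat ind-\'etale base change, every torsion Dieudonn\'e module $M$ is a quotient of a Dieudonn\'e module.
\end{proposition}
\begin{proof}
Locally, choose divided pairs $(x_i,y_i)$ for $1\le i\le a$ such that the $y_i$ generate $M$. Put $h=2a$, $x_{a+i}=y_i$ and $y_{a+i}=\Phi y_i$. Let $q\colon W(R)^h\to M$ be the surjection with $q(v_i)=x_i$. After localizing, its kernel is the image of an isogeny matrix $\iota$. By \ref{para:covers}, we may assume that we are in the split situation.

Call a pair $(g,\theta)$ \emph{adapted} if $g$ is invertible and
$$q(gv_i)=y_i,\qquad q(\theta v_i)=\nabla x_i\qquad(1\le i\le h).$$
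A suitable $\theta$ exists because $q$ is onto. To find $g$, choose matrices $A$ and $B$ with $(x_1,\dots,x_a)=(y_1,\dots,y_a)A$ and $(y_{a+1},\dots,y_h)=(y_1,\dots,y_a)B$, and take
$$g=\begin{pmatrix}1&0\\1-A&1\end{pmatrix}\begin{pmatrix}1&B-1\\0&1\end{pmatrix}.$$

Let $\mu'_i$ be the $i$-th diagonal entry of $\mu'$. Then $(\mu_i'x_i,y_i)$ is a divided pair for every $i\le h$. Also $\Phi x_i$ equals $py_i$ for $i\le a$ and $y_i$ for $i>a$. So for any adapted pair, $q$ intertwines $d+\theta$, $g\mu$ and $\mu'g^{-1}$ with $\nabla$, $\varphi$ and $\psi$. Moreover,
$$q\big(E(g,\theta)v_i\big)=\nabla y_i-\mu'_i\Phi\nabla x_i=0.$$
Hence there are unique matrices $\epsilon$, $\varphi_1$ and $\theta_1$ with
$$E(g,\theta)=\iota\epsilon g,\qquad g\mu F(\iota)=\iota\varphi_1,\qquad d\iota+\theta\iota=\iota\theta_1.$$

It suffices to find an adapted pair with $\epsilon=0$. Suppose that $\epsilon\in V^r\A^1$, and put $T\eta=\eta-\varphi_1F(\eta)\mu'g^{-1}$. By Proposition \ref{prop:approx}(c), $\epsilon\equiv T\eta+du\pmod{V^{r+1}}$ with $\eta\in V^r\A^1$ and $u\in V^{r+1}W(R)$. The pair $((1-\iota u)g,\ \theta-\iota\eta)$ is adapted. Using the three identities above, we find
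$$E\big((1-\iota u)g,\ \theta-\iota\eta\big)\equiv\iota(\epsilon-T\eta-du)g\equiv0\pmod{\iota V^{r+1}\A^1}.$$
So its matrix $\epsilon$ lies in $V^{r+1}\A^1$. Starting from $r=0$, the corrections converge to left multiples of $\iota$. The limit is an adapted pair on which $E$ vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
A homomorphism killed by $\M$ vanishes on all geometric fibers, and so vanishes because $X$ is reduced. Thus $\M$ is faithful, and fullness is a local question.

Let $f\colon\M(H')\to\M(H)$ be a morphism. Locally, embed $H$ and $H'$ in $p$-divisible groups $G$ and $G'$. The fiber product $\M(G')\times_{\M(H)}\M(G)$ is a Dieudonn\'e module by \ref{para:affine}, and it is an extension of $\M(G')$ by $\M(G/H)$. By Theorem \ref{thm:A}, it equals $\M(G'')$ for a $p$-divisible group $G''\supset G'$. Replacing $G'$ by $G''$, we may assume that $f$ lifts to a morphism $\M(G')\to\M(G)$. The lift maps $\M(G'/H')$ into $\M(G/H)$. Theorem \ref{thm:A} now gives compatible maps $G\to G'$ and $G/H\to G'/H'$. The induced map $H\to H'$ is sent to $f$.

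By full faithfulness and descent, as in the proof of Theorem \ref{thm:A}, essential surjectivity may be checked after the base change of Proposition \ref{prop:resolve}. There $M=M_0/M_1$ for Dieudonn\'e modules $M_1\subset M_0$ with $p^nM_0\subset M_1$. By Theorem \ref{thm:A}, the inclusion comes from a map $G_0\to G_1$ which has an inverse up to $p^n$. This map is an isogeny, and its kernel $H$ satisfies $\M(H)\simeq M$.
\end{proof}

\subsection{Comparison to flat cohomology}\label{sec:cohomology}

\begin{construction}\label{con:syn}
Let $M$ be a Dieudonn\'e module. By Lemma \ref{lem:integrable}, $M\otimes\W\Omega^*_X$ is a complex. Let $\mathcal N^*$ be the subcomplex obtained by replacing the term in degree $0$ with $\mathcal N^0=\Phi^{-1}(pM)$. For $M=M(g,\theta)$ we have $\mathcal N^0=W(R)^a\oplus VW(R)^{h-a}$. The maps $p^{i-1}\Phi$ in degree $i$ define a map of complexes $\Phi_1\colon\mathcal N^*\to M\otimes\W\Omega^*_X$. We set
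$$\Syn(M)=\mathrm{Cone}\big(\Phi_1-1\colon\mathcal N^*\to M\otimes\W\Omega^*_X\big)[-1].$$
In degrees at least $2$, the map $\Phi_1-1$ is bijective by $p$-adic completeness. So $\Syn(M)$ is quasi-isomorphic to the complex
\begin{equation}\label{eqn:syn}
\mathcal N^0\longrightarrow M\oplus(M\otimes\W\Omega^1_X)\longrightarrow M\otimes\W\Omega^1_X
\end{equation}
in degrees $0,1,2$, with differentials $x\mapsto(\Phi_1x-x,\nabla x)$ and $(z,\omega)\mapsto\nabla z+\omega-\Phi\omega$.
\end{construction}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Put $M=\M(G^\vee)$. Consider the rings $R$ which are ind-\'etale over an affine open of $X$; they generate the pro-\'etale topos (\cite[\S 4.2]{BS}). Let $A(R)=R\varprojlim_nR\Gamma_{\fppf}(\Spec R,G[p^n])$, and let $S(R)$ be the complex of sections of \eqref{eqn:syn} over $R$. Both satisfy descent. For $A$ this is because $R\Gamma_{\fppf}(-,G[p^n])$ satisfies \'etale descent and commutes with filtered colimits of rings. For $S$ it follows from Proposition \ref{prop:BLM}(5). It therefore suffices to identify $A$ and $S$ as complexes of sheaves.

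\emph{Step 1: both are locally concentrated in degrees $0$ and $1$.} By \ref{para:covers}, we may take $R=P/I$ in the split situation, with $M$ free. Apply Proposition \ref{prop:approx}(c) to $T=1-\Phi$ for $r=0,1,2,\dots$, noting that $\nabla u\equiv du\pmod{V^{r+1}}$ for $u\in V^{r+1}W(R)$. This shows that $H^2(S(R))=0$.

A faithfully flat \'etale $R$-algebra lifts to an \'etale $P$-algebra. The lift becomes faithfully flat after adding finitely many factors $P[1/f]$ with $f\in I$. Hence every \'etale cover of $\Spec R$ has a section, and $\Spec R$ has no higher \'etale cohomology. Each $G[p^n]$ has a two-term resolution by smooth affine group schemes (\cite[III, Appendix A]{Mi}), so its flat cohomology vanishes in degrees at least $2$. The transition maps on $H^1$ are then surjective. Thus $H^i(A(R))=0$ for $i\ge2$.

\emph{Step 2: both describe the same extensions.} By Step 1 and \cite[\S 1.4]{De}, it suffices to give an equivalence between the Picard stacks attached to $\tau_{\le1}A$ and $\tau_{\le1}S$. Since $A=R\Hom_{\fppf}(\Q_p/\Z_p,G)$, the first is the stack of extensions of $\Q_p/\Z_p$ by $G$. Such extensions are $p$-divisible groups. By duality and Theorem \ref{thm:A}, it is equivalent to the Picard stack of extensions of Dieudonn\'e modules
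$$0\to M\to M'\xrightarrow{\ \lambda\ }\M(\mu_{p^\infty})\to0.$$
Here $\M(\mu_{p^\infty})$ is $W\OO_X$, with $\nabla=d$ and $\Phi=pF$.

A $1$-cocycle $(z,\omega)$ of \eqref{eqn:syn} defines such an extension $M'=M\oplus W(R)e$, by
$$\Phi e=p(e+z),\qquad\psi e=Fe-\psi z,\qquad\nabla e=\omega.$$
Indeed, horizontality of $\varphi$ is exactly the cocycle condition. Sums of cocycles go to Baer sums. Another lift $e+x$ of $1$ satisfies $\Phi(e+x)\in pM'$ if and only if $x\in\mathcal N^0$, and using it changes $(z,\omega)$ by the coboundary of $x$. So we have a fully faithful morphism of Picard stacks.

To see that it is locally essentially surjective, write $M'=M(g,\theta)$, with standard basis $v_i$. From $\lambda\Phi=pF\lambda$ we get $\lambda(gv_i)=F\lambda(v_i)$ for $i\le a$ and $\lambda(gv_i)\in pW(R)$ for $i>a$. Since $\lambda$ is surjective, locally some $\lambda(v_i)$ with $i\le a$ is a unit. Then $e=v_i/\lambda(v_i)$ lifts $1$ and satisfies $\Phi e\in pM'$. Hence $M'$ comes from the cocycle $(\Phi(e)/p-e,\ \nabla e)$.
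\end{proof}

\begin{example}
For $G=\mu_{p^\infty}$ we have $M=W\OO_X$ and $\Phi=F$. In degree $0$, the map $\Phi_1-1$ is the bijection $Vx\mapsto x-Vx$. So on every seminormal $\F_p$-scheme there is an exact triangle
$$R\varprojlim_nR\Gamma_{\fppf}(X,\mu_{p^n})[1]\to R\Gamma(X,\W\Omega^1_X)\xrightarrow{F-1}R\Gamma(X,\W\Omega^1_X).$$
\end{example}

\end{document}
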